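# The tree property up to the first fixed point of the aleph function

Claude

*Autonomous unpublished manuscript*

**Abstract.** From supercompact cardinals we force the tree property at every regular cardinal from $\aleph_2$ to $\Theta^+$, where $\Theta$ is the least cardinal with $\aleph_\Theta=\Theta$. We also force GCH together with the super tree property at the successor of every singular cardinal. Finally, we show that the tree property, stationary reflection and approachability can hold together at $\aleph_{\omega+1}$.

## 1. Introduction

A regular cardinal $\lambda$ has the *tree property*, $\mathsf{TP}(\lambda)$, if every tree of height $\lambda$ with levels of size $<\lambda$ has a cofinal branch. Foreman and Magidor asked whether all regular cardinals above $\aleph_1$ can have it simultaneously.

Mitchell [Mi] obtained $\mathsf{TP}(\aleph_2)$, Abraham [Ab] added $\aleph_3$, and Cummings and Foreman [CF] obtained all $\aleph_n$ with $2\le n<\omega$. Neeman [N] added $\aleph_{\omega+1}$, and Unger [U3] added the remaining regular cardinals below $\aleph_{\omega\cdot2}$. The longest interval obtained so far is $[\aleph_2,\aleph_{\omega^2+3}]$, with $\aleph_{\omega^2}$ strong limit. It is due to Cummings, Hayut, Magidor, Neeman, Sinapova and Unger [C+].

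**Theorem A.** *If there is a proper class of supercompact cardinals, then in some forcing extension $\mathsf{TP}(\lambda)$ holds for every regular $\lambda$ with $\aleph_2\le\lambda\le\Theta^+$, where $\Theta$ is the least fixed point of the aleph function. In this extension $\Theta=\beth_\omega$.*

In particular, uncountably many consecutive regular cardinals can have the tree property. The interval ends at the successor of the first uncountable strong limit cardinal. Going further requires a failure of the singular cardinal hypothesis there, as in [C+]. We do not do this, and the full Foreman–Magidor question remains open.

Successors of singular cardinals have been the main obstacle to longer intervals. Magidor and Shelah [MS] obtained $\mathsf{TP}(\aleph_{\omega+1})$. Golshani and Hayut [GH] obtained the tree property on any prescribed countable initial segment of the successors of singulars. Adkisson [Ad] strengthened this to the super tree property $\mathsf{ITP}$, and obtained the strong tree property on segments of several cofinalities.

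**Theorem B.** *If there is a proper class of supercompact cardinals, then in some class forcing extension GCH holds and $\mathsf{ITP}(\mu^+)$ holds for every singular cardinal $\mu$.*

By Specker's theorem, these are the only successor cardinals at which GCH permits the tree property.

Gilton, Levine and Stejskalová [GLS] studied combinations of the tree property, stationary reflection and approachability at double successors. At successors of singulars, Fontanella and Magidor [FM] obtained the tree property with stationary reflection at $\aleph_{\omega^2+1}$. It was left open whether this is possible at $\aleph_{\omega+1}$, and whether the tree property is compatible with approachability at any successor of a singular; see [LH, §11]. Both answers are positive.

**Theorem C.** *If there are infinitely many supercompact cardinals, then in some forcing extension $\mathsf{ITP}(\aleph_{\omega+1})$ holds, every stationary subset of $\aleph_{\omega+1}$ reflects, and $\aleph_{\omega+1}$ has the approachability property.*

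The forcing for Theorem C is just the iterated Lévy collapse that Magidor [Ma] used for stationary reflection.

**Method.** Following [MS], one finds a branch through a $\mu^+$-tree by first finding a narrow subsystem. At small cardinals this step has relied on collapsing a specially chosen singular cardinal, and the choice is hard to make for many $\mu$ at once. Section 3 removes that collapse. We show that a generic ultrafilter added by sufficiently closed forcing induces ideals on the levels of the tree with a uniform bound, below $\mu$, on disjoint families of positive sets. This bound yields the narrow subsystem. Theorems B and C follow in Section 4. Sections 5–7 combine the argument with a long Mitchell-type iteration to prove Theorem A.

## 2. Preliminaries

Forcings are preorders. "$\tau$-closed" refers to decreasing sequences of length $<\tau$. We use standard facts about projections, term forcing and lifting embeddings from [Cu], together with the following. Here $\tau,\rho,\kappa$ are regular.

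* **Easton's lemma.** If $L$ is $\tau$-cc and $C$ is $\tau$-closed, then $C$ forces that $L$ is $\tau$-cc. Every ${<}\tau$-sequence of ordinals added by $L\times C$ is added by $L$.
* **Absorption** [Cu, §14]. If $\rho\le\nu$ and $R$ is $\rho$-closed of size $\le\nu$, then $R\times\mathrm{Col}(\rho,\nu)$ and $\mathrm{Col}(\rho,\nu)$ have isomorphic completions.
* **Square chain condition** [U2]. If $L\times L$ is $\kappa$-cc, then $L$ adds no new cofinal branch to a tree of height $\kappa$.
* **Indestructibility** (Laver; Apter [Ap]). There is a class forcing extension with the same supercompact cardinals in which each supercompact $\kappa$ remains supercompact after any $\kappa$-directed closed forcing.

We also need Unger's version [U1] of Silver's branch lemma, in the following form.

**Lemma 2.1.** *Suppose $\chi<\tau<\kappa$, with $\tau,\kappa$ regular and $2^\chi\ge\kappa$. Let $L$ be $\tau$-cc and $Q$ be $\tau$-closed. Then, over the extension by $L$, $Q$ adds no new cofinal branch to a $\kappa$-tree.*

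*Proof.* Take $\chi$ least, so $2^{<\chi}<\kappa$. Working below a condition, suppose $L\times Q$ forces that $\dot b$ is a new branch. Say $q_0,q_1$ are *separated at* $\alpha$ if, for densely many $l$, the conditions $(l,q_0)$ and $(l,q_1)$ decide some $\dot b(\beta)$ with $\beta\le\alpha$ differently.

Since $\dot b$ is new, any $l,q_0,q_1$ have extensions deciding some $\dot b(\beta)$ differently. Repeat this while building a maximal antichain in $L$, taking lower bounds in $Q$. The process ends in fewer than $\tau$ steps. So every $q$ has two extensions separated at some $\alpha<\kappa$.

Build a decreasing tree $\langle q_s:s\in2^{\le\chi}\rangle$ in which each pair $q_{s^\frown0},q_{s^\frown1}$ is separated. One $\delta<\kappa$ works for all pairs. For $x\in2^\chi$ choose $(l_x,q_x')\le(1,q_x)$ deciding $\dot b(\delta)$. By the chain condition, some $L$-generic contains $l_x$ for $\kappa$ many $x$. The corresponding nodes on level $\delta$ are distinct, a contradiction. ∎

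A list $\langle d_z\subseteq z:z\in P_\lambda(\zeta)\rangle$ is *thin* if $|\{d_z\cap x:z\supseteq x\}|<\lambda$ for club many $x$. The principle $\mathsf{ITP}(\lambda)$ says that for every $\zeta\ge\lambda$ and every thin list there is $b\subseteq\zeta$ such that $\{z:d_z=b\cap z\}$ is stationary. It implies $\mathsf{TP}(\lambda)$.

## 3. Branches at successors of singular cardinals

Fix a singular cardinal $\mu$, a limit ordinal $\theta<\mu$, and a strictly increasing sequence $\langle\mu_i:i<\theta\rangle$ of infinite cardinals cofinal in $\mu$. Fix also a $\mu^+$-directed partial order $\Lambda$, so every subset of size $\le\mu$ has an upper bound.

### 3.1. Diagonal forcings

**Definition 3.1.** A forcing $Q$ is *diagonal* if the following holds. Let $q_0\in Q$, and let $O_{x,i}$ ($x\in\Lambda$, $i<\theta$) be open subsets of $Q$ such that

> $(*)$ for all $q\le q_0$ and $i<\theta$, there are $x_0\in\Lambda$ and a set $E$ of at most $\mu_{i+1}$ extensions of $q$ such that $E\cap O_{x,i}\ne\emptyset$ for all $x\ge x_0$.

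Then there are $x\in\Lambda$ and $q\le q_0$ with $q\in\bigcap_{i<\theta}O_{x,i}$.

A projection of a diagonal forcing is diagonal: pull back the open sets and lift each member of $E$. Also, $Q$ is diagonal if it is diagonal in some outer model, for the same $\Lambda$ and $\langle\mu_i\rangle$. Indeed, $(*)$ is upward absolute and the conclusion is absolute.

**Lemma 3.2.** *Let $N$ be a model containing $\langle\mu_i\rangle$ in which $\tau$ is regular, $\theta<\tau<\mu$, and $\nu^{<\tau}<\mu$ for all $\nu<\mu$. In $N$, let $L$ be $\tau$-cc and $Q$ be $\tau$-closed. Then in any extension of $N$ by $L$, the forcing $Q$ is diagonal for every $\mu^+$-directed $\Lambda$.*

*Proof.* Work in $N$, below a condition of $L$ forcing that $\dot\Lambda$ is $\mu^+$-directed and that $q_0$ and the open sets $\dot O_{x,i}$ satisfy $(*)$. For $q\le q_0$ and $i<\theta$, choose names $\dot x(q,i)$ and $\dot E(q,i)$ for witnesses. By the chain condition, $\dot E(q,i)$ is covered by a set $E(q,i)\in N$ of at most $\mu_{i+1}\cdot\tau$ extensions of $q$.

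Choose a lower bound for each nonempty decreasing sequence in $Q$ of length $<\tau$. Let $Q_i$ be the closure of $\{q_0\}$ under these lower bounds and under adjoining $E(q,k)$ for $k\le i$. The sets $Q_i$ increase with $i$, and
$$|Q_i|\le(\mu_{i+1}\cdot\tau)^{<\tau}<\mu .$$
So there is a name $\dot x$ for an upper bound of all $\dot x(q,i)$ with $i<\theta$ and $q\in Q_i$.

We claim that each $q\in Q_i$ has an extension $q'\in Q_i$ such that $\Vdash_L q'\in\dot O_{\dot x,i}$. Build an antichain of conditions $l_\xi\in L$ and a decreasing sequence of conditions $r_\xi\in Q_i$ below $q$, with $l_\xi\Vdash r_\xi\in\dot O_{\dot x,i}$. If the antichain is not yet maximal, take $l$ incompatible with its members. Take $r\in Q_i$ below $q$ and all earlier $r_\eta$. Some $l_\xi\le l$ forces a particular $r_\xi\in E(r,i)$ into $\dot O_{\dot x,i}$. The construction ends before stage $\tau$, and a lower bound $q'\in Q_i$ proves the claim.

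Apply the claim successively for $i<\theta$, taking the chosen lower bounds at limits. A lower bound of the resulting sequence is forced to lie in every $\dot O_{\dot x,i}$. ∎

### 3.2. Narrowing a tree

A *$\Lambda$-tree* consists of nonempty sets $T_x$ ($x\in\Lambda$) of size $\le\mu$, with commuting restriction maps $t\mapsto t|x$ from $T_y$ to $T_x$ for $x\le y$. A *branch* is an element of the inverse limit. Write $X|x=\{t|x:t\in X\}$. A $\mu^+$-tree is a $\Lambda$-tree with $\Lambda=\mu^+$.

In the rest of this section $V$ denotes the model over which we force. A *generic ultrafilter system* on $T$ is a $Q$-name for a sequence $\langle D_x:x\in\Lambda\rangle$ such that:

* $D_x$ is an ultrafilter on $\mathcal P(T_x)^V$, closed under intersections of $\theta$-sequences from $V$;
* for $x\le y$, we have $X\in D_x$ if and only if $\{t\in T_y:t|x\in X\}\in D_y$.

Call $X\subseteq T_x$ *$q$-positive* if some extension of $q$ forces $X\in D_x$. Images and preimages of $q$-positive sets under the restriction maps are $q$-positive.

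The next lemma is the key step. It extends the idea of the Magidor–Shelah branch lemma [MS, §2] from generic branches to generic ultrafilters.

**Lemma 3.3.** *Let $Q$ be diagonal, and fix a generic ultrafilter system on $T$. For every $q_0$ there are $q\le q_0$ and a cardinal $\nu$ with $\theta\le\nu<\mu$ such that:*

1. *no $T_x$ contains $\nu$ pairwise disjoint $q$-positive sets;*
2. *there are sets $Y_x\subseteq T_x$ of size $\le\nu$ such that $(Y_z|x)\cap Y_x$ is $q$-positive whenever $x\le z$.*

*Proof.* Write $T_x=\bigcup_{i<\theta}T_x^i$ with $|T^i_x|\le\mu_i$, and let
$$O_{x,i}=\{q:q\Vdash T^i_x\notin D_x\}.$$
By the completeness of $D_x$, we have $\bigcap_iO_{x,i}=\emptyset$ for every $x$.

Suppose (1) fails for all $q\le q_0$ and all $\nu$. Given $q$ and $i$, choose $x_0$, pairwise disjoint sets $X_\xi\subseteq T_{x_0}$ for $\xi<\mu_{i+1}$, and conditions $r_\xi\le q$ forcing $X_\xi\in D_{x_0}$. If $x\ge x_0$, then $T^i_x|x_0$ has size $\le\mu_i$, so it misses some $X_\xi$. Then $r_\xi\in O_{x,i}$. Thus $(*)$ holds, contradicting that $Q$ is diagonal.

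Fix $q,\nu$ satisfying (1). For each $x$, some $T^i_x$ is $q$-positive. By directedness, one $i$ works for cofinally many $x$. Restricting, every $T_x$ has a $q$-positive subset of size $\le\mu_i$. Increase $\nu$ so that $\nu\ge\mu_i$.

Let $Y_x$ be the union of a maximal disjoint family of $q$-positive subsets of $T_x$ of size $\le\nu$. It is $q$-positive, and $|Y_x|\le\nu$ by (1). For $z\ge x$, the set $Y_z|x$ is $q$-positive, while $(Y_z|x)\setminus Y_x$ is not, by maximality. This gives (2). ∎

**Lemma 3.4.** *A diagonal forcing adds no new branch to a $\Lambda$-tree.*

*Proof.* Work below a condition forcing that $\dot b$ is a new branch. Apply Lemma 3.3 to the principal ultrafilters at the nodes $\dot b(x)$. We obtain $q$ and $\nu$ such that the set $B_x$ of possible values of $\dot b(x)$ below $q$ always has size $<\nu$. Restriction maps $B_y$ onto $B_x$.

Each $s\in B_x$ has two extensions in some $B_y$, since otherwise a condition below $q$ forcing $\dot b(x)=s$ would decide $\dot b$. By directedness, one $y$ works for all $s\in B_x$. Choose an increasing sequence $\langle x_\eta:\eta\le\nu\rangle$ such that $x_{\eta+1}$ works for $x_\eta$. Fix $t\in B_{x_\nu}$. For each $\eta<\nu$, some $t_\eta\in B_{x_\nu}$ agrees with $t$ at $x_\eta$ but not at $x_{\eta+1}$. The $t_\eta$ are distinct, a contradiction. ∎

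Say that $Q$ *adds a fine $\kappa$-complete ultrafilter on $\Lambda$* if it forces that there is an ultrafilter $D$ on $\mathcal P(\Lambda)^V$ which contains every set $\{z:z\ge x\}$ and is closed under intersections of ${<}\kappa$-sequences from $V$. If $\kappa>\theta$, any choice in $V$ of nodes $d_z\in T_z$ gives a generic ultrafilter system:
$$X\in D_x\iff\{z\ge x:d_z|x\in X\}\in D.\tag{1}$$

**Theorem 3.5.** *Suppose that for every $\nu<\mu$ some diagonal forcing adds a fine $\nu^+$-complete ultrafilter on $\Lambda$ and keeps $\Lambda$ $\nu^+$-directed. Then every $\Lambda$-tree has a branch.*

*Proof.* Use the hypothesis, formula (1) and Lemma 3.3 to obtain $\nu$ and $\langle Y_x\rangle$ in $V$. Enumerate $Y_z=\{t_z^\xi:\xi<\nu\}$, allowing repetitions. Now use the hypothesis for this $\nu$, and let $D$ be the resulting ultrafilter.

For each $x$, completeness gives $\xi_x<\nu$ and $s_x\in Y_x$ such that $t_z^{\xi_x}|x=s_x$ for $D$-almost all $z$. Since $\Lambda$ is still $\nu^+$-directed, $\xi_x$ is constant on a cofinal set. On that set the nodes $s_x$ cohere, so they determine a branch. It lies in $V$ by Lemma 3.4. ∎

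### 3.3. The super tree property

**Theorem 3.6.** *Let $\mu$ be a singular strong limit cardinal. Suppose that for all $\nu<\mu$ and all $\eta$, some $\nu^+$-closed forcing adds an elementary embedding $j:V\to M$, with $M$ transitive, such that*
$$\nu<\mathrm{crit}(j)<\mu,\qquad j(\mathrm{crit}(j))>\eta,\qquad j[\eta]\in M.$$
*Then $\mathsf{ITP}(\mu^+)$ holds.*

*Proof.* Take $\theta=\mathrm{cf}(\mu)$. By Lemma 3.2 with $L$ trivial, every $\theta^+$-closed forcing is diagonal.

Let $d$ be a list on $P_{\mu^+}(\zeta)$ whose thinness is witnessed by a club $\Lambda$. The sets $T_x=\{d_z\cap x:x\subseteq z\in\Lambda\}$ form a $\Lambda$-tree. We identify its branches with subsets of $\zeta$.

For $j$ as in the hypothesis with $\eta\ge|\Lambda|$, put $x^*=\bigcup j[\Lambda]$. Clubs are closed under small directed unions, so $x^*\in j(C)$ for every club $C\in V$. Hence $D=\{X\subseteq\Lambda:x^*\in j(X)\}$ is a fine $\nu^+$-complete ultrafilter whose members are stationary in $V$.

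Fix one such forcing $Q$ that is $\theta^+$-closed, with $\mathrm{crit}(j)>\theta$. Define $D_x$ by (1), using the given list. Take $q,\nu$ and $Y_z=\{t^\xi_z:\xi<\nu\}$ from Lemma 3.3. "Positive" will mean $q$-positive for this fixed system.

*Step 1: there is a set $B$ of at most $\nu$ branches such that $B|x=\{b\cap x:b\in B\}$ is positive for all $x$.*

Use a $(2^\nu)^+$-closed forcing to add a fine $(2^\nu)^+$-complete ultrafilter $D'$ on $\Lambda$. For $z\ge x$, let $h_{z,x}$ be the function $\xi\mapsto t_z^\xi|x$, restricted to those $\xi$ whose value lies in $Y_x$. Its range is positive. For fixed $x$ there are at most $2^\nu$ such functions, so $h_{z,x}$ equals a fixed $h_x$ for $D'$-almost all $z$.

By closure, $\Lambda$ is still $(2^\nu)^+$-directed. So $\mathrm{dom}(h_x)$ has a constant value $K$ on a cofinal set of $x$. For $\xi\in K$, the nodes $h_x(\xi)$ on this set determine a branch $b_\xi$. Each $b_\xi$ is in $V$ by Lemma 3.4, and $B=\{b_\xi:\xi\in K\}$ is in $V$ by closure. The set $B|x$ is positive for cofinally many $x$, and hence for all $x$.

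*Step 2: there is $x$ such that for no $y\ge x$ is the set*
$$Z_{x,y}=\{t\in T_y:t|x\in B|x,\ t\notin B|y\}$$
*positive.*

Otherwise choose an increasing sequence $\langle x_\xi:\xi\le\nu\rangle$ with every $Z_{x_\xi,x_{\xi+1}}$ positive. The preimages of these sets in $T_{x_\nu}$ are pairwise disjoint, contradicting Lemma 3.3(1).

*Step 3.* Force with $Q$ below an extension of $q$ that forces $B|x\in D_x$. By Step 2, $B|y\in D_y$ for all $y\ge x$. So for each such $y$, some $b\in j(B)$ satisfies
$$j(d)_{x^*}\cap j(y)=b\cap j(y).$$
Once $y$ is large enough that distinct members of $B$ differ on $y$, this $b$ is unique and independent of $y$. Hence $j(d)_{x^*}=b\cap x^*$.

It follows that $\{z:\exists b\in B\ (d_z=b\cap z)\}$ belongs to $D$, so it is stationary in $V$. Since $|B|<\mu$, a single $b\in B$ works stationarily often. ∎

## 4. Proofs of Theorems B and C

The following lifting argument goes back to Magidor [Ma].

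**Lemma 4.1.** *Let $\kappa$ be supercompact and $\rho<\kappa$ regular, and let $\dot R$ be a $\mathrm{Col}(\rho,{<}\kappa)$-name for a $\kappa$-directed closed forcing. Over the extension by $\mathrm{Col}(\rho,{<}\kappa)*\dot R$, for every $\eta$, some $\rho$-closed forcing adds an elementary embedding $j$ of that extension with critical point $\kappa$, with $j(\kappa)>\eta$, and with $j[\eta]$ in the target model.*

*Proof.* Increase $\eta$ beyond the size of the forcing, and take an $\eta$-supercompactness embedding $j$ in $V$. By absorption, $\mathrm{Col}(\rho,{<}j(\kappa))$ is equivalent to
$$\mathrm{Col}(\rho,{<}\kappa)*\big(\dot R\times\mathrm{Col}(\rho,[\kappa,j(\kappa)))\big).$$
Force with the last factor and lift $j$ through the collapse. The target model is still closed under $\eta$-sequences. It contains the pointwise image of the $R$-generic, which therefore has a lower bound in $j(R)$. Force with $j(R)$ below this bound and lift again. Both steps are $\rho$-closed. ∎

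**Proof of Theorem B.** Let $\rho_0=\omega$, and let $\rho_{i+1}$ be the least supercompact above $\rho_i$. For limit $i$, let $\rho_i$ be the least regular cardinal $\ge\sup_{k<i}\rho_k$. Iterate $\mathrm{Col}(\rho_i,{<}\rho_{i+1})$, taking direct limits when $\sup_{k<i}\rho_k$ is regular and inverse limits otherwise.

By the usual factorization [Cu, §7], the first $i+1$ steps form a $\rho_{i+1}$-cc forcing of size $\rho_{i+1}$, and the remainder is $\rho_{i+1}$-directed closed. So ZFC is preserved, and no cofinality that is at least $\rho_{i+1}$ drops below $\rho_{i+1}$. It follows that the infinite regular cardinals of the extension are exactly the $\rho_i$, and that $2^{\rho_i}=\rho_{i+1}$. If $\mu$ is singular there, the collapse at $\mu^+$ forces $2^\mu=\mu^+$. Thus GCH holds.

A singular $\mu$ is a limit of cardinals $\rho_{i+1}$, and $\rho_{i+1}$ is still supercompact after the first $i$ steps. Lemma 4.1 and Theorem 3.6 give $\mathsf{ITP}(\mu^+)$ after every sufficiently long initial segment of the iteration. For fixed $\zeta$, a sufficiently late tail adds no elements or subsets of $P_{\mu^+}(\zeta)$ and no lists on it. So $\mathsf{ITP}(\mu^+)$ holds in the final model. ∎

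**Proof of Theorem C.** Let $W$ be the extension by the first $\omega$ steps of this iteration. In $W$ we have $\rho_n=\aleph_n$, the cardinal $\mu=\aleph_\omega$ is strong limit, and $\lambda=(\mu^+)^V=\aleph_{\omega+1}$. As above, $\mathsf{ITP}(\lambda)$ holds. The other two properties follow by known arguments of Shelah and Magidor, which we include.

Approachability asks for a sequence $\langle a_\alpha:\alpha<\lambda\rangle$ such that club many $\delta$ have a cofinal subset of order type $\mathrm{cf}(\delta)$ whose proper initial segments all lie in $\{a_\alpha:\alpha<\delta\}$. In $V$, write each $\beta<\lambda$ as an increasing union $\bigcup_{m<\omega}B_{\beta,m}$ with $|B_{\beta,m}|<\mu$. In $W$, let $\langle a_\alpha:\alpha<\lambda\rangle$ enumerate all subsets of these sets. For club many $\delta$, all subsets of each $B_{\beta,m}$ with $\beta<\delta$ are enumerated before $\delta$.

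Fix such a $\delta$. Countable cofinality is trivial, so suppose $\mathrm{cf}^W(\delta)=\rho_n$ with $n\ge1$. In $V$, take a $\rho_n$-complete ultrafilter on $\delta$ containing the final segments. There are $m$ and an unbounded $X\subseteq\delta$ such that each $\alpha\in X$ lies in $B_{\beta,m}$ for almost all $\beta$. So every subset of $X$ of size $<\rho_n$ is contained in some $B_{\beta,m}$ with $\beta<\delta$. This remains true in $W$, where sets of ordinals of size $<\rho_n$ are covered by such sets from $V$. Any cofinal subset of $X$ of order type $\rho_n$ is as required.

For reflection, we may assume that the stationary set $S\subseteq\lambda$ consists of points of cofinality $<\rho_n$, for some $n$. Under approachability, $\rho_n$-closed forcing preserves the stationarity of such sets (Shelah; see [E]). Lemma 4.1 gives an embedding $j$ with critical point $\rho_{n+1}$, added by $\rho_n$-closed forcing, such that $\sup j[\lambda]<j(\lambda)$. Then $j[S]$ is stationary in $\sup j[\lambda]$. So $j(S)$ reflects, and by elementarity $S$ reflects. ∎

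## 5. The forcing for Theorem A

The forcing is a Mitchell-type iteration. As in [N], its Cohen parts come from the ground model. As in [U3], the double successor of a singular cardinal is handled by adding Cohen subsets to a smaller regular cardinal.

Assume that $V$ has a proper class of supercompact cardinals, all indestructible.

### 5.1. Blocks and types

Define a continuous increasing sequence by $\kappa_0=\omega$ and
$$\kappa_{i+1}=\begin{cases}\kappa_i^+&\text{if $i$ is $0$ or a limit},\\ \text{the least supercompact above }\kappa_i&\text{if $i$ is a successor}.\end{cases}$$
Let $\Theta$ be least with $\kappa_\Theta=\Theta$. Then $\mathrm{cf}(\Theta)=\omega$, and $\kappa_i$ is singular for every limit $i\le\Theta$.

Call $\tau$ *good* if $\tau=\kappa_{k+1}$, where $k<\Theta$ and $\kappa_k$ is regular. The good cardinals are $\omega_1$ and the supercompacts $\kappa_{i+2}$ for $i<\Theta$.

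For $i<\Theta$, *block $i$* is the interval $[\kappa_{i+1},\kappa_{i+2})$. Its *type* is the regular cardinal
$$\chi_i=\begin{cases}\kappa_i&\text{if $i$ is $0$ or a successor},\\ \kappa_{e+2}&\text{if $i$ is a limit and }\kappa_e\le i<\kappa_{e+1}.\end{cases}$$
In the second case $e<i$, so $\chi_i<\kappa_i$. The types have the following property.

> **(T)** If $k<\Theta$ and $\kappa_k$ is regular, then $\{i:\chi_i\le\kappa_k\}$ is a bounded subset of $\kappa_k$.

Indeed, a nonlimit $i$ in this set satisfies $i\le k<\kappa_k$. If a limit $i$ is in it, then $k$ is a successor and $i<\kappa_{k-1}$.

A *coordinate* is a member of a block. A coordinate $\alpha$ in block $i$ has type $\chi_i$, and we put $\rho(\alpha)=\kappa_{i+1}$. If $\alpha=\kappa_{i+1}$, put $f(\alpha)=\alpha$. Otherwise, following Menas, let $f(\alpha)$ be the least cardinal $\nu\ge\alpha$ such that $\alpha$ is not $\nu$-supercompact. A cardinal that is supercompact up to a supercompact is itself supercompact, so $f(\alpha)<\kappa_{i+2}$.

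### 5.2. The iteration

A *Cohen product* is a full-support product $\prod_\chi\mathrm{Add}(\chi,I_\chi)$ computed in $V$, where $\chi$ ranges over regular cardinals $\kappa_k<\Theta$. Its *types* are those $\chi$ with $I_\chi\neq\emptyset$. Superscripts ${<}\tau$ and ${\ge}\tau$ denote the factors with types in those ranges, both for the product and for its generic. For good $\tau$, the first factor is $\tau$-Knaster by the $\Delta$-system lemma, and the second is $\tau$-directed closed.

Let $A$ be the Cohen product in which $I_\chi$ is the set of coordinates of type $\chi$. We define $U_\beta$ and $P_\beta$ by recursion on $\beta\le\Theta$.

A member of $U_\beta$ is a function $u$ on the coordinates below $\beta$ such that:

* $u(\alpha)$ is a canonical $P_\alpha$-name for an element of $\mathrm{Col}(\rho(\alpha),f(\alpha))$, that is, for a sequence of length $<\rho(\alpha)$ of ordinals below $f(\alpha)$;
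* the support $\{\alpha:u(\alpha)\ne\check\emptyset\}$ meets each block $i$ in a set of size $<\kappa_{i+1}$.

We identify $u$ with its restriction to its support. Order $U_\beta$ by $u'\le u$ if $\Vdash_{P_\alpha}u'(\alpha)\supseteq u(\alpha)$ for all $\alpha$.

The forcing $P_\beta$ has underlying set $(A{\restriction}\beta)\times U_\beta$. We put $(p',u')\le(p,u)$ if $p'\le p$ and, for all coordinates $\alpha<\beta$,
$$(p',u'){\restriction}\alpha\Vdash_{P_\alpha}u'(\alpha)\supseteq u(\alpha).$$
For $\alpha<\beta$, $P_\alpha$ is a complete subforcing of $P_\beta$. Put $P=P_\Theta$ and $U=U_\Theta$.

The next lemma is the usual projection analysis of Abraham [Ab].

**Lemma 5.1.** *Let $\preceq$ be a preorder on $(A{\restriction}\beta)\times U_\beta$ that contains the product order and is contained in the order of $P_\beta$. Then the identity is a projection from $\preceq$ to $P_\beta$.*

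*Proof.* Suppose $(p',u')\le(p,u)$ in $P_\beta$. Let $u''(\alpha)$ name $u'(\alpha)$ if $u'(\alpha)\supseteq u(\alpha)$, and $u(\alpha)$ otherwise. Then $(p',u'')$ extends $(p,u)$ in the product order. By induction on $\alpha$, its restriction to $\alpha$ is equivalent in $P_\alpha$ to that of $(p',u')$. ∎

Let $G$ be $P$-generic and let $W=V[G]$. Write $G_\beta$ for the restriction of $G$ to $P_\beta$, $a$ for the $A$-generic, and $g_\alpha$ for the collapsing function added at $\alpha$. Put $W_\gamma=V[G_\gamma][a]$.

For $(p,u)\in P_\beta$ we have
$$(p,u)\in G_\beta\iff p\in a\ \text{ and }\ u(\alpha)^{G_\alpha}\subseteq g_\alpha\text{ for all }\alpha.\tag{2}$$
For the reverse implication, take $(p',u')\in G_\beta$ forcing the right side, with $p'\le p$. Then $(p',u'){\restriction}\alpha$ forces $u'(\alpha)\supseteq u(\alpha)$. Otherwise we could extend the condition so as to make its value at $\alpha$ incompatible with $u(\alpha)$. So $(p',u')\le(p,u)$.

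For good $\tau$, define in $V$
$$L_\tau=P_\tau\times\big(A^{<\tau}{\restriction}[\tau,\Theta)\big),\qquad C_\tau=A^{\ge\tau}\times\big(U{\restriction}[\tau,\Theta)\big).$$
All coordinates below $\tau$ have type $<\tau$. So Lemma 5.1 gives projections
$$A\times U\longrightarrow L_\tau\times C_\tau\longrightarrow P.$$

**Lemma 5.2.** *Let $\tau$ be good.*

1. *$L_\tau$ is $\tau$-Knaster and $C_\tau$ is $\tau$-closed.*
2. *$A\times U$ preserves the regularity of every regular $\kappa_i$ with $i\le\Theta+1$. In $W$, $\kappa_i=\aleph_i$ for all $i\le\Theta+1$.*
3. *Every set of ordinals of size $<\tau$ in $W$ belongs to $W_\tau$ and is covered by a set of size $<\tau$ in $V$.*
4. *Let $V\subseteq W'\subseteq W$ be an intermediate model. In $V$, let $Z$ be $\tau$-closed and $Y$ be $\tau$-Knaster. Then over $W'$, $Z$ adds no ${<}\tau$-sequences of ordinals and forces that $Y$ is $\tau$-cc.*

*Proof.* $U_{\omega_1}$ is trivial. If $\tau=\kappa_{i+2}$, then supports in $U_\tau$ have size $\le\kappa_{i+1}$, and $|U_\alpha|<\tau$ for $\alpha<\tau$. So $U_\tau$ is $\tau$-Knaster by the $\Delta$-system lemma, and hence so is $L_\tau$.

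We show by induction on $\beta$ that $(A{\restriction}\beta)\times U_\beta$ preserves the regular $\kappa_i$. For coordinates $\alpha<\beta$, the induction hypothesis makes $\rho(\alpha)$ regular after $P_\alpha$. So $U{\restriction}[\tau,\beta)$ is $\tau$-closed, by taking names for unions. Thus, for each good $\tau$, our forcing is a product of a $\tau$-cc forcing and a $\tau$-closed forcing. By Easton's lemma, no cofinality $\ge\tau$ drops below $\tau$. This preserves the good cardinals. It also preserves $\kappa_\delta^+$ for limit $\delta$, since $\kappa_\delta$ is a singular limit of good cardinals.

This proves (1) and the first part of (2). The functions $g_\alpha$ collapse every member of block $i$ to $\kappa_{i+1}$, which gives the rest of (2).

For (3) and (4), force over $W$ to obtain an $L_\tau\times C_\tau$-generic $\ell\times c$ projecting to $G$. All ${<}\tau$-sequences of ordinals in $V[\ell\times c]$ lie in $V[\ell]\subseteq W_\tau$. This gives (3).

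Let $z$ be $Z$-generic over $V[\ell\times c]$. Apply Easton's lemma to $C_\tau\times Z$, first with $L_\tau$ and then with $L_\tau\times Y$. It shows that $z$ adds no ${<}\tau$-sequences over $V[\ell\times c]$, and that $Y$ is $\tau$-cc in $V[\ell\times c][z]$. The second fact passes down to $W'[z]$. So does the first, because by genericity of $z$, a set of ordinals in $W'[z]\cap V[\ell\times c]$ lies in $W'$. ∎

In particular, $\Theta$ is the least fixed point of the aleph function in $W$. By (T), $|L_\tau|<\Theta$ for each good $\tau$. All bounded subsets of $\tau$ in $W$ are added by $L_\tau$, so $\Theta$ is strong limit in $W$. For limit $\delta<\Theta$, block $\delta$ makes $2^{\chi_\delta}>\kappa_\delta$. Hence $\Theta=\beth_\omega^W$.

### 5.3. Terms over an initial segment

For $\beta<\gamma\le\Theta$, define $U(\beta,\gamma)\in V[G_\beta]$ as follows. Its underlying set is $U{\restriction}[\beta,\gamma)$. We put $v'\le v$ if there is $r\in G_\beta$ such that $r\Vdash_{P_\alpha}v'(\alpha)\supseteq v(\alpha)$ for all coordinates $\alpha\in[\beta,\gamma)$.

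**Lemma 5.3.** *Let $\tau\le\beta$ be good. In $V[G_\beta]$, every directed $E\subseteq U(\beta,\gamma)$ of size $<\tau$ has a lower bound $w$. Moreover, $w$ can be chosen so that $w(\alpha)^{G_\alpha}=\bigcup_{v\in E}v(\alpha)^{G_\alpha}$ for every $\alpha$.*

*Proof.* By Lemma 5.2(3), $E$ is covered by a set of size $<\tau$ in $V$. So one permitted support $s\in V$ contains the supports of all members of $E$. Take a name $\dot E$ and $r\in G_\beta$ forcing that $\dot E$ is directed, has size $<\tau$, and has all supports inside $s$.

For $\alpha\in s$, let $w(\alpha)$ name $\bigcup_{v\in\dot E}v(\alpha)$ if this is a condition in the collapse, and $\emptyset$ otherwise. Since $\rho(\alpha)\ge\tau$ is regular after $P_\alpha$, the condition $r$ forces the first alternative. For $v\in E$, an extension of $r$ in $G_\beta$ forcing $v\in\dot E$ witnesses $w\le v$. ∎

## 6. Generic ultrafilters

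Throughout this section fix a block $i$, and write $\rho=\kappa_{i+1}$ and $\kappa=\kappa_{i+2}$. Fix $\gamma>\kappa$ that is good or equal to $\Theta$. Let
$$R=U(\kappa,\gamma)\in V[G_\kappa],\qquad S=\{v\in R:(1,v)\in G_\gamma\}\in V[G_\gamma],$$
where $S$ carries the order of $R$. By Lemma 5.3, $R$ is $\kappa$-directed closed in $V[G_\kappa]$.

**Lemma 6.1.**

1. *Forcing with $S$ over $W_\gamma$ produces a filter $H$ that is $R$-generic over $V[G_\kappa][a]$. The resulting model is $W^*=V[G_\kappa][a][H]$, and $G_\gamma\in V[G_\kappa][a{\restriction}\gamma][H]$.*
2. *Every decreasing sequence in $S$ of length $<\kappa$ that belongs to $V[G_\kappa]$ has a lower bound in $S$.*

*Proof.* Order $(A{\restriction}\gamma)\times U_\gamma$ by putting $(p',u')\preceq(p,u)$ when:

* $p'\le p$, and $(p',u'){\restriction}\kappa\le(p,u){\restriction}\kappa$ in $P_\kappa$;
* $(p',u'){\restriction}\kappa\Vdash_{P_\alpha}u'(\alpha)\supseteq u(\alpha)$ for all coordinates $\alpha\in[\kappa,\gamma)$.

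This is a dense subset of $(P_\kappa*\dot R)\times A{\restriction}[\kappa,\gamma)$, and it projects to $P_\gamma$ by Lemma 5.1. The quotient forcing is $(G_\gamma,\preceq)$.

The map $(p,u)\mapsto u{\restriction}[\kappa,\gamma)$ sends this quotient onto $S$ and preserves order. It also preserves incompatibility. Suppose the images of two conditions have a common lower bound $v\in S$. Choose $r\in G_\kappa$ witnessing both inequalities and extending the restrictions of both conditions to $\kappa$. Combine $r$, the term $v$, and the union of the two Cohen parts on $[\kappa,\gamma)$. The result is a common $\preceq$-extension, and it lies in $G_\gamma$ by (2).

So the quotient is equivalent to $S$. Adding the independent factor $A{\restriction}[\gamma,\Theta)$ gives part (1). Part (2) follows from Lemma 5.3 and formula (2). ∎

The next proof absorbs $R$ into one collapse coordinate of the Mitchell quotient, as in [GLS, §3.1].

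**Lemma 6.2.** *There are forcings $A'$ and $Q$, not depending on $H$, such that:*

1. *$A'$ is a Cohen product, and each of its types is less than $\kappa$ and is the type of some coordinate $\ge\rho$;*
2. *$Q\in V[G_\kappa][a^{\ge\kappa}]$, and $Q$ is $\tau$-closed in that model for every good $\tau\le\rho$;*
3. *over $W^*$, $A'\times Q$ adds a fine $\kappa$-complete ultrafilter on each $\lambda\in[\kappa,\Theta^+]$ that is regular in $W$.*

*Proof.* Put $V'=V[a^{\ge\kappa}]$. By indestructibility $\kappa$ is supercompact in $V'$, and $V'$ has the same $V_\kappa$ as $V$. Let $A_0=A^{<\kappa}{\restriction}[\kappa,\Theta)$, with generic $a_0$. Then $W^*$ is an extension of $V'$ by $(P_\kappa*\dot R)\times A_0$. By Lemma 5.2(4), in $V'[G_\kappa]$ the forcing $R$ is $\kappa$-directed closed and $A_0$ is $\kappa$-cc.

In $V'$, take $\eta=\beth_\eta>\Theta$ and an embedding $j:V'\to M$ with critical point $\kappa$, $j(\kappa)>\eta$ and ${}^\eta M\subseteq M$.

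*The forcings.* Conditions of $A_0$ have size $<\kappa$, and its types are at most $\rho$. So $j$ identifies $A_0$ with a factor of $j(A_0)$, and $j(A_0)\cong A_0\times A_1$ for a Cohen product $A_1$ whose types occur in $A_0$. Put
$$A'=\mathrm{Add}(\chi_i,[\kappa,j(\kappa)))\times A_1 .$$
This satisfies (1).

The iteration $j(P_\kappa)$ begins with $P_\kappa\subseteq V_\kappa$, and its last block is $[\rho,j(\kappa))$. Let $Q$ be $U(\kappa,j(\kappa))$ as defined for this iteration in $M[G_\kappa]$. Lemma 5.3 for the forcings $U(\beta,\kappa)$, $\beta<\kappa$, remains true in $V'$. So by elementarity $Q$ is $\tau$-closed in $M[G_\kappa]$ for good $\tau\le\rho$. Since $P_\kappa$ is $\kappa$-cc, $M[G_\kappa]$ is closed under $\kappa$-sequences in $V'[G_\kappa]$. This gives (2).

*Absorbing $R$.* As in Lemma 6.1, $j(P_\kappa)$ is a projection of $(P_\kappa*\dot Q)\times\mathrm{Add}(\chi_i,[\kappa,j(\kappa)))$. Coordinate $\kappa$ is a direct factor of $Q$, equivalent to $\mathrm{Col}(\rho,j(f)(\kappa))$ as computed in $M[G_\kappa]$.

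The definition of $f$ on $(\rho,\kappa)$ is evaluated in $V_\kappa$, and $\kappa$ is ${<}\eta$-supercompact in $M$. Hence $j(f)(\kappa)\ge\eta>|R|$. By absorption, $Q$ is equivalent in $M[G_\kappa]$ to $R\times Q$, in such a way that the $R$-generic is recovered from coordinate $\kappa$.

Let $a'\times K$ be $A'\times Q$-generic over $W^*$. From $G_\kappa$, $H\times K$, $a_0$ and $a'$ we obtain a generic $\hat G\times\hat a$ for $j(P_\kappa)\times j(A_0)$ over $M$, such that
$$G_\kappa\subseteq\hat G,\qquad H\in M[\hat G],\qquad j[a_0]\subseteq\hat a .$$

*Lifting.* Lift $j$ to $V'[G_\kappa]\to M[\hat G]$. The restriction of $j$ to the underlying set of $R$ is in $M$, so $j[H]\in M[\hat G]$. This is a directed set of size $<j(\kappa)$, and $j(R)$ is $j(\kappa)$-directed closed in $M[\hat G]$. Force over $W^*[a'\times K]$ with $j(R)$ below a lower bound of $j[H]$, obtaining $\hat H$. Then $j$ lifts to
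$$j:W^*\to M[\hat G][\hat a][\hat H].$$
Since $\sup j[\lambda]<j(\lambda)$, the set
$$D=\{X\in\mathcal P(\lambda)^{W^*}:\sup j[\lambda]\in j(X)\}$$
is a fine $\kappa$-complete ultrafilter over $W^*$.

It remains to remove $\hat H$. Let $\mathcal N\in V'$ be the set of nice $(P_\kappa*\dot R)\times A_0$-names for subsets of $\lambda$. Then $|\mathcal N|<\eta$, so $\mathcal N$ and $j{\restriction}\mathcal N$ lie in $M$. Hence the set of names in $\mathcal N$ whose value lies in $D$ belongs to $M[\hat G][\hat a][\hat H]$. In $M[\hat G]$, $j(A_0)$ is $j(\kappa)$-cc and $j(R)$ is $j(\kappa)$-closed. By Easton's lemma this set of names belongs to $M[\hat G][\hat a]\subseteq W^*[a'\times K]$. Therefore $D\in W^*[a'\times K]$. ∎

**Lemma 6.3.** *Let $a'$ be $A'$-generic over $W^*$, let $\tau\le\kappa$ be good, and put*
$$N_\tau=V[G_\kappa][a^{\ge\tau}][(a')^{\ge\tau}][H].$$

1. *$N_\tau$ has the same ${<}\tau$-sequences of ordinals as $V[G_\kappa]$.*
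2. *Every Cohen product with types $<\tau$ is $\tau$-cc in $N_\tau$. The model $W^*[a']$ is an extension of $N_\tau$ by such a product.*
3. *If $\tau\le\rho$, then $Q$ is $\tau$-closed in $N_\tau$.*

*Proof.* The model $V[G_\kappa][a^{\ge\tau}][(a')^{\ge\tau}]$ is an extension of $V[G_\kappa]$ by a forcing that is $\tau$-closed in $V$. By Lemma 5.2(4), it has no new ${<}\tau$-sequences, and Cohen products with types $<\tau$ are $\tau$-cc in it. In particular $R$ is still $\tau$-closed there, so adding $H$ preserves both facts. What remains to be added is the generic for $(A^{<\tau}{\restriction}[\kappa,\Theta))\times(A')^{<\tau}$. Part (3) follows from (1) and Lemma 6.2(2). ∎

## 7. Proof of Theorem A

Every regular cardinal of $W$ in $[\aleph_2,\Theta^+]$ is either $\kappa_{i+2}$ for some $i<\Theta$, or $\kappa_\delta^+$ for some limit $\delta\le\Theta$.

### 7.1. Successors of regular cardinals

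Let $\kappa=\kappa_{i+2}$, and let $T\in W$ be a $\kappa$-tree on the set $\kappa$. Put $\gamma=\kappa_{i+3}$. By Lemma 5.2(3), $T\in W_\gamma$. We use Section 6 with this $i$ and $\gamma$.

Write $\chi_i=\kappa_k$ and let $\tau=\kappa_{k+1}$. Then $\tau$ is good and $\chi_i<\tau\le\rho$. Block $i$ adds $\kappa$ subsets of $\chi_i$. So $2^{\chi_i}\ge\kappa$ in every extension of $V[G_\kappa]$ in which $\kappa$ is a cardinal.

Force with $S\times A'\times Q$ over $W_\gamma$. By Lemma 6.2 there is a fine $\kappa$-complete ultrafilter on $\kappa$ over $W^*$. Choose nodes $d_\beta\in T_\beta$ in $W_\gamma$. For each $\alpha$, the node $d_\beta|\alpha$ is constant for almost all $\beta$. These constant values form a cofinal branch $b$. We remove the three forcings in turn.

*Removing $Q$.* By Lemma 6.3 at $\kappa$, the cardinal $\kappa$ is regular in $W^*[a']$. By Lemma 6.3 at $\tau$, the model $W^*[a']$ is a $\tau$-cc extension of $N_\tau$, and $Q$ is $\tau$-closed in $N_\tau$. Lemma 2.1, applied in $N_\tau$, gives $b\in W^*[a']$.

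*Removing $A'$.* We have $W^*=N_\kappa[a_0]$, and $A_0\times A'\times A'$ is $\kappa$-cc in $N_\kappa$. So $A'\times A'$ is $\kappa$-cc in $W^*$, and $b\in W^*$.

*Removing $S$.* Let $N=V[G_\gamma][a^{\ge\tau}]$. The coordinates in $[\kappa,\gamma)$ have type $\chi_{i+1}=\rho\ge\tau$. So $N\subseteq N_\tau$ by Lemma 6.1(1). Hence $N$ has the same ${<}\tau$-sequences of ordinals as $V[G_\kappa]$, and $S$ is $\tau$-closed in $N$ by Lemma 6.1(2). Also, $W_\gamma$ is an extension of $N$ by $A^{<\tau}{\restriction}[\gamma,\Theta)$, which is $\tau$-cc in $N$. Lemma 2.1, applied in $N$, gives $b\in W_\gamma$.

Thus $\mathsf{TP}(\kappa)$ holds in $W$.

### 7.2. Successors of singular cardinals

Let $\mu=\kappa_\delta$, where $\delta\le\Theta$ is a limit, and let $\lambda=\mu^+$. Put $\gamma=\kappa_{\delta+2}$ if $\delta<\Theta$, and $\gamma=\Theta$ otherwise. Every $\lambda$-tree on $\lambda$ in $W$ belongs to $W_\gamma$. So it suffices to verify the hypothesis of Theorem 3.5 in $W_\gamma$, with $\Lambda=\lambda$.

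Let $\theta=\mathrm{cf}^V(\delta)$. Choose in $V$ an increasing $\theta$-sequence of cardinals $\kappa_\xi$ cofinal in $\mu$, and use it as the fixed sequence of Section 3. That section does not require $\theta$ to remain a cardinal.

Take $k$ with $\kappa_k\le\theta<\kappa_{k+1}$. Since $\theta$ is regular in $V$, $k$ is not a limit. So $\tau=\kappa_{k+1}$ is good, and $\theta<\tau<\mu$. By (T), the indices of the blocks of type $<\tau$ are bounded in $\kappa_k\le\delta$.

Let $\nu<\mu$. Choose a successor ordinal $i<\delta$ such that $\rho=\kappa_{i+1}$ exceeds $\nu$ and $\tau$, and every block from $i$ onward has type $\ge\tau$. Then $\rho$ is good. Use Section 6 with this $i$ and $\gamma$, and put
$$F=S\times A'\times Q\in W_\gamma .$$
We check the three required properties.

*$F$ adds a fine $\nu^+$-complete ultrafilter on $\lambda$.* Restrict the ultrafilter of Lemma 6.2 to the sets in $W_\gamma$.

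*$F$ forces $\mathrm{cf}(\lambda)>\nu$.* By Lemma 6.3 at $\rho$, the extension by $F$ is an extension of $N_\rho$ by a product of a $\rho$-cc forcing and a $\rho$-closed forcing. In $N_\rho$ we have $\mathrm{cf}(\lambda)\ge\rho$. By Easton's lemma this is preserved.

*$F$ is diagonal.* It suffices to show this in an outer model. Force over $W$ to obtain an $L_\tau\times C_\tau$-generic $\ell\times c$ projecting to $G$. By Lemma 5.2(2), in $V[\ell\times c]$ the $\kappa_\xi\le\mu$ are cardinals and $\lambda$ is regular.

All coordinates of type $<\tau$ lie below $\rho$, so $\ell\in V[G_\kappa]$. By Easton's lemma, $V[\ell\times c]$ therefore has the same ${<}\tau$-sequences of ordinals as $V[G_\kappa]$. By Lemmas 6.1(2) and 6.2(2), $S\times Q$ is $\tau$-closed in $V[\ell\times c]$.

Put $N=V[c]$. In $N$, choose an $L_\tau$-name for $S\times Q$ that is forced to be $\tau$-closed, and let $\tilde Q$ be its term forcing. Then $\tilde Q$ is $\tau$-closed in $N$. In $N[\ell]$, evaluation of terms is a projection from $\tilde Q$ to $S\times Q$. By Lemma 6.2(1) and the choice of $i$, all types of $A'$ are $\ge\tau$. So $A'$ is $\tau$-closed in $V$, and hence in $N$.

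In $N$ the forcing $L_\tau$ is $\tau$-cc. Also $\sigma^{<\tau}<\mu$ in $N$ for all $\sigma<\mu$, since $\mu$ is strong limit in $V$ and $c$ adds no ${<}\tau$-sequences. By Lemma 3.2, $\tilde Q\times A'$ is diagonal in $N[\ell]$. So its projection $F$ is diagonal in $N[\ell]$, and hence in the inner model $W_\gamma$.

Theorem 3.5 now gives a cofinal branch through every $\lambda$-tree of $W_\gamma$. Thus $\mathsf{TP}(\lambda)$ holds in $W$, and Theorem A is proved. ∎
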